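\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{quA}[thmA]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\sacl}{\operatorname{sacl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\PGL}{\mathrm{PGL}_2(\mathbb{Z})}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

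\title{Stable autocommutator length is not rational on free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that stable autocommutator length takes irrational values on free groups of rank at least $3$ and on closed hyperbolic surface groups, and that no algorithm can compare it with a rational number. This answers a question of Fournier-Facio and Wade, and is in contrast with Calegari's theorem on stable commutator length in free groups.

Both conclusions also hold for ordinary stable commutator length on mapping class groups of complexity at least $3$, on $\Aut(F_n)$ for $n \geq 3$, and on $\Out(F_n)$ for $n \geq 4$. They follow from a criterion for acylindrically hyperbolic groups that contain a product of two free groups.
\end{abstract}

\section{Introduction}

Let $G$ be a group. The \emph{stable commutator length} $\scl(g)$ of an element $g \in [G,G]$ is the linear growth rate of the number of commutators needed to write $g^n$. If we allow all \emph{autocommutators} $\phi(h)h^{-1}$, where $\phi \in \Aut(G)$ and $h \in G$, we obtain the \emph{stable autocommutator length} $\sacl(g)$. These two quantities are dual to homogeneous quasimorphisms and to $\Aut$-invariant homogeneous quasimorphisms, respectively \cite{Bav, KKMM}.

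The model for what one would like to know about such invariants is Calegari's theorem: on a free group, $\scl$ is rational, and an algorithm computes it exactly \cite{CalFree}. Rationality has since been proved for many free products and graphs of groups \cite{Chen1, Chen2}. It fails for general finitely presented groups, by examples of Zhuang \cite{Zhuang} that answered a question of Gromov. Those examples, like the later ones of Fournier-Facio and Lodha \cite{FFL}, are central extensions of groups acting on the circle, in which $\scl$ is read off from a rotation number. \\

Invariant quasimorphisms are harder to find. Their existence on free groups was a question of Ab\'ert, answered by Brandenbursky and Marcinkowski in rank $2$ \cite{BM}, and by Fournier-Facio and Wade in all ranks \cite{FFW}. The latter authors showed that $\sacl$ is unbounded on a large class of groups, including all non-elementary hyperbolic groups, and asked whether the analogue of Calegari's theorem holds:

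\begin{quA}[{\cite[Section 3]{FFW}}]
Is $\sacl$ rational on these groups?
\end{quA}

We show that both halves of Calegari's theorem fail for $\sacl$, already on free groups:

\begin{thmA}[Section \ref{s:end}]
\label{thm:sacl}
Let $N$ be a free group of finite rank at least $3$, or the fundamental group of a closed orientable surface of genus at least $2$.
\begin{enumerate}
\item For every sufficiently large integer $m$ there is $g \in N$ with
\[ \sacl(g) = 3m + \frac{3-\sqrt5}{4}. \]
\item There is $q \in \mathbb{Q}$ such that no algorithm decides, given $g \in N$, whether $\sacl(g) < q$, and no algorithm decides whether $\sacl(g) = q$.
\end{enumerate}
\end{thmA}

As in \cite{FFW}, our lower bounds come from the automorphism group. So we also settle the rationality problem for ordinary stable commutator length on automorphism groups and their relatives:

\begin{thmA}[Section \ref{s:end}]
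\label{thm:scl}
Both statements of Theorem \ref{thm:sacl} hold for $\scl$ on each of the following groups:
\begin{enumerate}
\item the mapping class group of an orientable surface of genus $\gamma$ with $p$ punctures, where $3\gamma - 3 + p \geq 3$;
\item $\Out(F_n)$, for $n \geq 4$;
\item $\Aut(F_n)$, for $n \geq 3$.
\end{enumerate}
\end{thmA}

In particular, these groups contain elements of finite $\scl$ that bound no extremal surface. On mapping class groups, earlier work established positivity and lower bounds \cite{EK, CF}, culminating in the description of all elements with positive $\scl$ by Bestvina, Bromberg and Fujiwara \cite{BBF16}. We know of no earlier irrational value for any of the groups in Theorem \ref{thm:scl}. \\

Both theorems follow from one criterion. Call a subgroup $L \leq G$ \emph{extendable} if every homogeneous quasimorphism on $L$ is the restriction of one on $G$. For a normal subgroup $N \leq G$, let $\scl_{G,N}$ be the mixed stable commutator length (Section \ref{s:qm}).

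\begin{thmA}[Section \ref{s:criterion}]
\label{thm:criterion}
Let $G$ be a finitely generated acylindrically hyperbolic group with no non-trivial finite normal subgroup, and let $N \leq G$ be normal. Suppose that $G$ has an extendable subgroup $K_1 \times K_2$, where $K_1, K_2$ are finitely generated non-abelian free groups and $K_2 \leq N$. Then both statements of Theorem \ref{thm:sacl} hold for the functions $\scl_G$ and $\scl_{G,N}$ on $N$.
\end{thmA}

Here is the idea. We write down an element $g$ in which elements of $K_1 \times K_2$ are separated by long generic words. An efficient surface bounding $g$ must cancel the long words in pairs (Lemma \ref{lem:matching}). In doing so, it strings the elements between them into cyclic words of its own choosing. These words can be capped off at no cost only if they cancel in both factors at once, and this lets us encode a rewriting rule. The Fibonacci substitution gives an optimum that is approached by longer and longer Fibonacci words. The relations of a group with unsolvable word problem give undecidability.

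Several ideas here come from earlier work. Cutting a surface along matched letters is the method of \cite{CalFree, Chen1}. That generic substitutions should preserve $\scl$ was shown for free groups by Calegari and Walker \cite{CW}. The encoding of a presentation in a product of free groups is due to Mihailova \cite{Mih}, and was used in mapping class groups by Bridson \cite{Bridson}. Our way of extending quasimorphisms is that of Hull and Osin \cite{HO} (see also \cite{Tao}), carried out with the projections of \cite{BBF15, BBFS}.

For free groups, the main difficulty in applying Theorem \ref{thm:criterion} is that $K_2$ must consist of inner automorphisms with large centralisers. Such elements are elliptic in every acylindrical action on a hyperbolic space, so the quasimorphisms of \cite{FFW} do not see them. In Proposition \ref{prop:inner} we build a projection system that does, by adapting the persistence of long intersections of Genevois and Horbez \cite{GH}. \\

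\textbf{Outline:} Section \ref{s:qm} recalls the dual descriptions of $\scl$. In Section \ref{s:bbf} we use projections to extend quasimorphisms and to control surfaces. In Section \ref{s:systems} we introduce rewriting systems and prove Theorem \ref{thm:criterion}. Theorems \ref{thm:sacl} and \ref{thm:scl} are proved in Section \ref{s:proofs}, and Section \ref{s:outlook} lists what remains open.

\section{Quasimorphisms and surfaces}
\label{s:qm}

We write $D(f) = \sup |f(g) + f(h) - f(gh)|$ for the defect of a quasimorphism $f$. Every quasimorphism is at bounded distance from a homogeneous one, its homogenisation. Homogeneous quasimorphisms are conjugacy-invariant and additive on commuting elements \cite[Section 2.2]{scl}. In particular, a homogeneous quasimorphism on a direct product is the sum of its restrictions to the factors.

For a normal subgroup $N \leq G$, the \emph{mixed stable commutator length} $\scl_{G,N}$ is the stable word length on $N$ with respect to the commutators $[g,h]$, where $g \in G$ and $h \in N$. It is extended by homogeneity to elements with a power in $[G,N]$, and is infinite otherwise. We have $\scl_G = \scl_{G,G} \leq \scl_{G,N}$. If $N$ has trivial centre, then $\sacl_N = \scl_{\Aut(N),N}$.

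\begin{theorem}[Bavard duality \cite{Bav, KKMM}]
\label{thm:bavard}
Let $g \in N$ and $\alpha \geq 0$. Then $\scl_{G,N}(g) \leq \alpha$ if and only if $|f(g)| \leq 2\alpha D(f)$ for every $G$-invariant homogeneous quasimorphism $f$ on $N$.
\end{theorem}

Homomorphisms are included here: for them, the inequality says that a power of $g$ lies in $[G,N]$.

A \emph{surface over $G$} is a compact oriented surface $S$, without closed components, together with a map to a $K(G,1)$. Let $\chi^-(S)$ be the sum of the negative Euler characteristics of its components. If the boundary components of $S$ represent $g_1, \ldots, g_r$, then every homogeneous quasimorphism $f$ on $G$ satisfies
\begin{equation}
\label{eq:surface}
\Big| \sum_i f(g_i) \Big| \leq -\chi^-(S) \, D(f).
\end{equation}
If the $g_i$ are positive powers of $g$ whose exponents add up to $n$, we say that $S$ \emph{bounds $g$ with degree $n$}. Then $\scl_G(g)$ is the infimum of $-\chi^-(S)/2n$ over all such surfaces. For these facts see \cite[Sections 2.1 and 2.6]{scl}.

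\section{The Bestvina--Bromberg--Fujiwara machinery}
\label{s:bbf}

\subsection{Projection systems}

\begin{definition}
A \emph{projection system} for $G$ is a set $\bY$ of connected graphs, with an action of $G$ on their disjoint union, and a partition of $\bY$ into finitely many \emph{colours} that are permuted by $G$. We regard the elements of $G$ as additional one-point graphs, which belong to every colour. For distinct $X, Y$ of the same colour we are given a non-empty set of vertices $\pi_Y(X) \subset Y$, equivariantly. Writing $d_Y(X,Z) = \diam(\pi_Y(X) \cup \pi_Y(Z))$, we require that for some $\theta$, within each colour:
\begin{itemize}
\item[(P0)] $d_Y(X,X) \leq \theta$;
\item[(P1)] if $d_Y(X,Z) > \theta$, then $d_X(Y,Z) \leq \theta$;
\item[(P2)] for given $X$ and $Z$, only finitely many $Y$ satisfy $d_Y(X,Z) > \theta$.
\end{itemize}
\end{definition}

\begin{remark}
\label{rem:points}
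It is enough to check the axioms for members of $\bY$, provided that the sets $\pi_Y(g)$ are uniformly bounded and the following holds. For each $g \in G$ and each colour, there is $X_g \in \bY$ of that colour such that $\pi_Y(g)$ is uniformly close to $\pi_Y(X_g)$ for all other $Y$ of that colour. Indeed, (P1) for $Z = g$ then follows from (P1) for $Z = X_g$, or from (P0) when $X_g \in \{X,Y\}$.
\end{remark}

By \cite[Theorem 4.1 and Lemma 4.13]{BBFS}, we may move the projections by a bounded amount, equivariantly, and increase $\theta$, so that (P1) takes an exact form:
\begin{equation}
\label{eq:exact}
d_Y(X,Z) > \theta \quad \Longrightarrow \quad \pi_X(Y) = \pi_X(Z).
\end{equation}
We always assume that this has been done. Fix a colour, and let $\bY(g,g')$ be the finite set of $Y$ of that colour with $d_Y(g,g') > 2\theta$. It is totally ordered by declaring $Y' < Y$ if $d_{Y'}(g,Y) > \theta$, and exchanging $g$ and $g'$ reverses the order \cite[Lemma 2.2 and Proposition 2.3]{BBFS}. The next lemma is a form of \cite[Lemma 3.9]{HO} and \cite[Lemma 3.6]{BBFS}.

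\begin{lemma}
\label{lem:tripod}
Let $g_1, g_2, g_3 \in G$.
\begin{enumerate}
\item If $Y' < Y$ in $\bY(g_1,g_2)$ and $d_Y(g_1,g_3) > \theta$, then $\pi_{Y'}(g_3) = \pi_{Y'}(g_2)$.
\item For all but at most two $Y \in \bY(g_1,g_2)$, the set $\pi_Y(g_3)$ is equal to $\pi_Y(g_1)$ or to $\pi_Y(g_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Item 1, \eqref{eq:exact} gives $\pi_Y(Y') = \pi_Y(g_1)$. So for $i = 2,3$ we have $d_Y(Y',g_i) > \theta$, and hence $\pi_{Y'}(g_i) = \pi_{Y'}(Y)$. For Item 2, every $Y \in \bY(g_1,g_2)$ satisfies $d_Y(g_1,g_3) > \theta$ or $d_Y(g_3,g_2) > \theta$. By Item 1 and its mirror image, the only possible exceptions are the last $Y$ of the first kind and the first $Y$ of the second kind.
\end{proof}

\subsection{Extending quasimorphisms}

\begin{lemma}
\label{lem:extend}
Let $\Gamma$ act on a connected graph $\mathcal{Y}$, transitively on vertices and with finitely many orbits of edges. Let $\bY$ be a projection system for $G$ whose members are copies of $\mathcal{Y}$, such that every map $g \colon Y \to gY$ is given by an element of $\Gamma$. Let $f$ be a homogeneous quasimorphism on $\Gamma$ that vanishes on vertex stabilisers, and let $\kappa \geq 2\theta$.

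Then there is a homogeneous quasimorphism $\tilde f$ on $G$ with the following property. If $g$ preserves $Y_1, \ldots, Y_r$, acting on them as $\gamma_1, \ldots, \gamma_r$, and $d_Y(1,g^j) \leq \kappa$ for all other $Y$ and all $j \geq 1$, then $\tilde f(g) = \sum_i f(\gamma_i)$.
\end{lemma}

\begin{proof}
Fix a vertex $y_0$. An element that moves $y_0$ a bounded distance is a product of boundedly many elements from the stabiliser of $y_0$ and from a fixed finite set. So $f$ is bounded on such elements. For bounded sets of vertices $B, B'$, let $\Phi(B,B')$ be the average of the supremum and the infimum of $f(\gamma^{-1}\gamma')$, taken over $\gamma y_0 \in B$ and $\gamma' y_0 \in B'$. This function is antisymmetric and $\Gamma$-invariant. Set
\[ \Phi(g,g') = \sum_{Y \,:\, d_Y(g,g') > \kappa} \Phi\big(\pi_Y(g), \pi_Y(g')\big), \]
and consider $\Phi(g_1,g_2) + \Phi(g_2,g_3) + \Phi(g_3,g_1)$. Each $Y$ contributes a uniformly bounded amount, and contributes zero if two of the sets $\pi_Y(g_i)$ coincide. By Lemma \ref{lem:tripod}, at most six $Y$ of each colour contribute. So $g \mapsto \Phi(1,g)$ is a quasimorphism, and we let $\tilde f$ be its homogenisation. For $g$ as in the statement, $\Phi(1,g^j) = \sum_i f(\gamma_i^j) + O(1)$.
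\end{proof}

For the rest of this section, $G$ is a countable acylindrically hyperbolic group with no non-trivial finite normal subgroup, and $N$ is an infinite normal subgroup. We fix a hyperbolic Cayley graph $Z$ on which $G$ acts acylindrically and non-elementarily \cite[Theorem 1.2]{Osin}.

\begin{lemma}
\label{lem:schottky}
For every $r \geq 2$ there is a free subgroup $H \leq N$ of rank $r$ whose cosets, viewed as Cayley trees and equipped with nearest point projections in $Z$, form a projection system with one colour. The subgroup $H$ is extendable in $G$.
\end{lemma}

\begin{proof}
The action of $N$ is non-elementary \cite[Lemma 7.1]{Osin}. The maximal finite subgroup normalised by $N$ is normal in $G$, hence trivial. So $N$ contains a loxodromic element that generates a maximal virtually cyclic subgroup of $G$ \cite[Lemmas 5.5 and 5.6]{Hull}. Choose a finitely generated non-elementary subgroup of $N$ containing it. By the main theorem of Maher and Sisto \cite[Section 2]{MS}, $r$ independent random elements of this subgroup freely generate a subgroup $H$ that is quasi-isometrically embedded in $Z$ and geometrically separated. Thus the projection of $gH$ to $H$ is uniformly bounded for $g \notin H$. Such a family satisfies (P0)--(P2) \cite[Section 4.5]{DGO}, and Remark \ref{rem:points} applies with $X_g = gH$. Extendability follows from Lemma \ref{lem:extend} with $\Gamma = H$, or from \cite{HO}.
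\end{proof}

\subsection{Matching arcs}

Let $P \leq G$ be a subgroup, and let $\xi_1, \xi_2, \ldots \in G$. A \emph{labelled surface} is a surface over $G$ whose boundary is divided into edges, with all vertices mapping to the base point. Each edge is either a \emph{letter}, labelled by some $\xi_i^{\pm 1}$, or a \emph{run}, labelled by an element of $P$, and it maps to a loop representing its label. Each boundary component either alternates between letters and runs, or consists of a single run, which we then call \emph{closed}.

A \emph{matching arc} is a properly embedded arc from a letter $\xi_i$ to a letter $\xi_i^{-1}$ with the following property: the path that starts at the initial vertex of the first letter, follows the arc, and ends at the terminal vertex of the second letter, is trivial in $G$. Cutting along a matching arc gives a labelled surface with two fewer letters, whose Euler characteristic is larger by one. The run before each of the two letters is joined to the run after the other.

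\begin{lemma}
\label{lem:matching}
If $P$ has bounded orbits in $Z$, then there are $\xi_1, \xi_2, \ldots \in N$ such that every labelled surface $S$ with $t$ letters and no matching arc satisfies $-\chi^-(S) \geq 5t$.
\end{lemma}

\begin{proof}
Let $H = \langle h_1, h_2 \rangle$ be given by Lemma \ref{lem:schottky}. Choose an integer $\kappa \geq 2\theta + 2$ so large that:
\begin{itemize}
\item $\pi_H(1)$ lies in the ball of radius $\kappa$ about $1$;
\item $d_Y(1,h) \leq \kappa$ for all $h \in H$ and all $Y \neq H$;
\item $d_Y(1,h) \leq \kappa$ for all $h \in P$ and all $Y$.
\end{itemize}
The last condition can be met because nearest point projections are coarsely Lipschitz.

A \emph{marker} is a segment in a tree $Y \in \bY$ that reads $h_1 h_2^j h_1$, with $j > \kappa$, in one of its two directions. The group $G$ acts freely on markers. A pair $(g,g')$ \emph{crosses} a marker in $Y$ if each edge of the marker separates $\pi_Y(g)$ from $\pi_Y(g')$. In this case $Y \in \bY(g,g')$. Two markers in $Y$ that are crossed by the same pair lie on a geodesic and share at most one edge. So the markers crossed by $(g,g')$ are totally ordered, first by the order on $\bY(g,g')$ and then by their position in the tree. Which of two such markers comes first depends only on $g$.

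Choose pairwise disjoint sets $J_1, J_2, \ldots$, each consisting of $240$ integers larger than $\kappa$, and put
\[ \xi_i = h_1^{\kappa+1} \prod_{j \in J_i} h_2^j \, h_1^{\kappa+1}. \]
By the choice of $\kappa$, the pair $(1,\xi_i)$ crosses exactly $240$ markers, one for each $j \in J_i$. For $h \in P$, the pair $(1,h)$ crosses none.

Now let $g_1, g_2, g_3 \in G$. Call a marker crossed by $(g_1,g_2)$ \emph{early} if it is crossed by $(g_1,g_3)$, and \emph{late} if it is crossed by $(g_3,g_2)$. No marker is both. We claim that the early markers precede the late ones, and that at most four markers are neither.

In a tree $Y$, the edges separating $\pi_Y(g_1)$ from $\pi_Y(g_2)$ form a segment. The convex hull of $\pi_Y(g_3)$ projects to a subsegment $I$ of length at most $\theta$. Markers before $I$ are early, and markers after $I$ are late. At most two other markers occur, because markers are longer than $\theta + 2$. By Lemma \ref{lem:tripod}(2), at most two trees contain markers that are neither early nor late. By Lemma \ref{lem:tripod}(1), if $Y$ contains an early marker then no earlier tree contains a late one. This proves the claim.

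To prove the lemma we may assume that $S$ is connected and that $t \geq 1$. Put $c = -\chi^-(S)$. There are at most $c+1$ closed runs. Insert one more boundary edge with trivial label, and triangulate $S$ without adding vertices. The number of triangles is the number of boundary edges minus $2\chi(S)$, so it is at most $(2t + c + 2) + 2c \leq 3c + 4t$.

The vertices of the universal cover of $S$ are equivariantly labelled by elements of $G$. On each edge, place one point for each marker crossed by its pair of endpoints, in order. By the claim, in each triangle we can join the points that carry the same marker by disjoint arcs, leaving at most $12$ loose ends. This descends to a system of disjoint embedded curves and arcs in $S$.

Suppose that one of these arcs has both ends on $\partial S$, and lift it to the universal cover. Runs carry no points, so both ends lie on letters. They carry the same marker. As the $J_i$ are disjoint and $G$ acts freely on markers, both letters have endpoints labelled $\{g, g\xi_i\}$, for the same $g$ and $i$. All vertices immediately to the left of the arc project to the same side of the marker. Hence the two vertices labelled $g$ are on the same side of the arc, and the oriented boundary reads $\xi_i$ at one end and $\xi_i^{-1}$ at the other. So we have found a matching arc, which is impossible.

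Therefore each of the $240t$ points on $\partial S$ is joined to its own loose end. This gives $240 t \leq 12(3c + 4t)$, and so $c \geq 5t$.
\end{proof}

\section{Rewriting systems}
\label{s:systems}

\emph{Positive words} are non-empty words without inverses. For a positive word $W$ in $a, b$, we write $|W|_a$ and $|W|_b$ for the numbers of occurrences of the letters. We write $\nu(W)$ for the number of occurrences of $bb$ in $W$ read cyclically, so that $\nu(b^j) = j$.

\begin{definition}
A \emph{system} consists of finitely generated free groups $K_1$ and $K_2$, a basis $\cA$ of $K_1$, homomorphisms $u, v \colon K_1 \to K_2$, non-commuting elements $a, b \in K_2$, and a non-trivial element $d \in K_2$.

A \emph{solution of value $p/n$} consists of finite lists $\mathbf{W}$ and $\mathbf{V}$ of positive words, in $\{a,b\}$ and in $\cA$ respectively, with the following properties. Each of the letters $a$, $b$ and $s \in \cA$ occurs $n$ times in total. The one-letter word $b$ occurs at least $p$ times in $\mathbf{W}$. Every homogeneous quasimorphism $f$ on $K_2$ satisfies
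\begin{equation}
\label{eq:solution}
\sum_{W \in \mathbf{W}} f(W) - n f(d) + \sum_{V \in \mathbf{V}} \big( f(u(V)) - f(v(V)) \big) = 0.
\end{equation}

A \emph{certificate of value $\sigma$} is a homogeneous quasimorphism $f$ on $K_2$ for which there are $\eta_a, \eta_b \in \mathbb{R}$ such that, for all positive words $V$ and $W$,
\[ f(u(V)) \geq f(v(V)), \qquad f(W) \geq \nu(W) + \eta_a |W|_a + \eta_b |W|_b, \qquad f(d) - \eta_a - \eta_b \leq \sigma. \]
\end{definition}

\subsection{Two examples}

Let $\tau = (1+\sqrt5)/2$, and let $\phi$ be the substitution $a \mapsto ab$, $b \mapsto a$. The \emph{Fibonacci system} has $K_1 = K_2 = F(a,b)$, $\cA = \{a,b\}$, $u = \mathrm{id}$, $v = \phi$ and $d = b$.

\begin{proposition}
\label{prop:fib}
The Fibonacci system has a certificate of value $1/\tau$, and solutions whose values tend to $1/\tau$.
\end{proposition}

\begin{proof}
Let $\mathsf{F}_j$ be the Fibonacci numbers, with $\mathsf{F}_{-1} = 1$ and $\mathsf{F}_0 = 0$. The word $\phi^j(b)$ contains $\mathsf{F}_j$ letters $a$ and $\mathsf{F}_{j-1}$ letters $b$. For $k \geq 3$, put $n = \mathsf{F}_{k+1} - 1$, $p = \mathsf{F}_k - 1$ and $p' = \mathsf{F}_{k-1} - 1$. Let $\mathbf{W}$ consist of $\phi^k(b)$, $p$ copies of $b$, and $p'$ copies of $a$. Let $\mathbf{V}$ consist of $b, \phi(b), \ldots, \phi^{k-1}(b)$, and $p'$ further copies of $b$. Each letter occurs $n$ times in each list. The left-hand side of \eqref{eq:solution} telescopes to $(p + p' + 1 - n) f(b) = 0$. So this is a solution, and $p/n \to 1/\tau$ as $k \to \infty$.

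For the certificate, let $\eta(W) = |W|_a - \tau |W|_b$, so that $\eta \circ \phi = -\eta/\tau$. Every prefix of $\phi^k(b)$ has the form $\phi(W)$ or $\phi(W)a$, where $W$ is a possibly empty prefix of $\phi^{k-1}(b)$. Since $\tau^2/\tau + 1 = \tau^2$, induction shows that $|\eta| \leq \tau^2$ on all these prefixes. Let $\psi(W)$ be $\eta(W)$ plus $\tau^2$ times the number of occurrences of $bb$ in $W$, not read cyclically. Then
\begin{equation}
\label{eq:piece}
\psi(W) \leq j + 2\tau^2 \quad \text{for every subword $W$ of $\phi^k(b)^j$.}
\end{equation}
For $k = 0$ this follows from $\tau^2 - \tau = 1$. For $k \geq 1$ it follows from the bound on prefixes, because $bb$ does not occur and $|\eta(\phi^k(b))| \leq 1$.

Define $\gamma(W)$ as the minimum of $\sum_i (j_i + 8)$ over all factorisations $W = W_1 \cdots W_r$ in which each $W_i$ is a subword of some $\phi^{k_i}(b)^{j_i}$. Such factorisations exist, because $a = \phi(b)$. Directly from the definition,
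\[ \gamma(WW') \leq \gamma(W) + \gamma(W') \leq \gamma(WW') + 9, \qquad \gamma(\phi(W)) \leq \gamma(W), \qquad \gamma(b^j) \leq j + 8. \]
Each junction in a factorisation adds at most $\tau^2$ to $\psi$, and $3\tau^2 < 8$. So \eqref{eq:piece} gives $\psi(W) \leq \gamma(W)$.

For a reduced word $g \in F(a,b)$, let $\gamma^+(g)$ be the sum of $\gamma$ over its maximal positive subwords. The function $\gamma^+(g) - \gamma^+(g^{-1})$ is antisymmetric, and is additive up to an error of $9$ on products without cancellation. It is therefore a quasimorphism. Let $f$ be its homogenisation divided by $\tau^2$. On positive words we have $\tau^2 f(W) = \lim \gamma(W^j)/j$, so
\[ f(W) \geq f(\phi(W)), \qquad f(W) \geq \nu(W) + \tau^{-2}|W|_a - \tau^{-1}|W|_b, \qquad f(b) \leq \tau^{-2}. \]
Thus $f$ is a certificate of value $1/\tau$.
\end{proof}

For the second example, fix a torsion-free finitely presented group $Q = \langle B \mid \mathcal{R} \rangle$ with unsolvable word problem, such as the one in \cite{Britton}. Let $K_2$ be free on $B \sqcup \{b\}$. The alphabet $\cA$ has a letter $s_y$ for each $y \in B^{\pm 1} \cup \{b\}$, and letters $s_\rho, s'_\rho$ for each $\rho \in \mathcal{R}^{\pm 1}$. The map $(u,v)$ is given by
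\[ s_y \mapsto (y,y), \qquad s_\rho \mapsto (\rho,1), \qquad s'_\rho \mapsto (1,\rho). \]
For each non-trivial $a \in F(B)$, we obtain a system by setting $d = ab$.

\begin{proposition}
\label{prop:word}
All these systems have a solution of value $0$. If $a = 1$ in $Q$, then there is a solution of positive value. There is a single quasimorphism $f$ that is a certificate of value $0$ whenever $a \neq 1$ in $Q$.
\end{proposition}

\begin{proof}
The lists $\mathbf{W} = (ab)$ and $\mathbf{V} = (s)_{s \in \cA}$ form a solution of value $0$, since the terms for $s_\rho$ and $s'_\rho$ cancel.

Suppose that $a = 1$ in $Q$. Writing $a$ as a product of conjugates of relators gives a positive word $V$, not involving the $s'_\rho$, with $u(V) = a$ and $v(V) = 1$. Let $V'$ be obtained from $V$ by replacing each $s_\rho$ with $s'_\rho$. For large $n$, let $\mathbf{W}$ consist of $a$, $b$, and $n-1$ copies of $ab$. Let $\mathbf{V}$ consist of $Vs_b$, $V'$, and enough one-letter words for each letter to occur $n$ times. The one-letter words $s_\rho$ and $s'_\rho$ are used equally often, so their terms cancel. The words $Vs_b$ and $V'$ contribute $f(ab) - f(b) - f(a)$, and the other terms of \eqref{eq:solution} contribute the opposite. This is a solution of value $1/n$.

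Finally, send an element of $Q * \langle b \rangle$ with normal form $q_0 b^{j_1} q_1 \cdots b^{j_r} q_r$ to $\sum_i (j_i - \operatorname{sign} j_i)$. This is a quasimorphism, of the kind introduced by Rolli \cite{Rolli}. Let $f$ be the pullback of its homogenisation to $K_2$. Then $f \circ u = f \circ v$. If $a \neq 1$ in $Q$, then $a$ has infinite order there, so $f(W) = \nu(W)$ for all positive words $W$ in $a,b$. In particular $f(d) = 0$, and we may take $\eta_a = \eta_b = 0$.
\end{proof}

\subsection{From systems to group elements}

Let $G$, $N$ and $P = K_1 \times K_2$ be as in Theorem \ref{thm:criterion}, and consider a system on $K_1, K_2$. The group $P$ is neither virtually cyclic nor acylindrically hyperbolic, so it has bounded orbits in $Z$ \cite[Theorem 1.1 and Corollary 7.2]{Osin}. Thus Lemma \ref{lem:matching} applies.

Fix $m \geq 1$, and put $k = 2 + m|\cA|$. Let $x_0, \ldots, x_m, z_1, \ldots, z_k \in N$ be distinct terms of the sequence $(\xi_i)$. Define
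\[ w_a = \prod_{i=1}^m x_i^{-1} a\, x_i\, d^{-1}, \qquad w_b = \prod_{i=1}^m x_i^{-1} b\, x_i, \qquad r_V = x_0^{-1}\, V u(V)\, x_0\, \big(V v(V)\big)^{-1} \quad (V \in K_1). \]
These elements lie in $N$. Let $y_1, \ldots, y_k$ be the list consisting of $w_a$, $w_b$, and $m$ copies of $r_s$ for each $s \in \cA$. Put
\[ g = \prod_{j=1}^k z_j^{-1} y_j z_j, \qquad q = m(|\cA| + 1) + \tfrac12. \]
The word for $g$ contains $k + 2m + m|\cA| = 2q+1$ letters $x_i, z_j$, and as many inverse letters.

\begin{proposition}
\label{prop:upper}
If the system has a solution of value $\sigma$, then $\scl_{G,N}(g) \leq q - \sigma/2$.
\end{proposition}

\begin{proof}
Let $f$ be a $G$-invariant homogeneous quasimorphism on $N$, with defect $D$.

Let $W = s_1 \cdots s_l$ be a positive word in $a,b$. Take $l$ annuli, each with one boundary component reading $w_{s_j}$. Along their other boundary components, for each $1 \leq i \leq m$ and each $j$ modulo $l$, attach a band joining the letter $x_i$ of $w_{s_j}$ to the letter $x_i^{-1}$ of $w_{s_{j+1}}$. This gives a connected surface over $N$ with Euler characteristic $-ml$. Its new boundary components, oriented to be homologous to the old ones, read $m$ copies of $W$, together with powers of $d$ of total exponent $-m|W|_a$. By \eqref{eq:surface},
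\[ \Big| \sum_j f(w_{s_j}) - m f(W) + m |W|_a f(d) \Big| \leq m l D. \]
For $W = b$ the bound improves to $(m-1)D$, since $w_b$ is a product of $m$ conjugates of $b$.

Next let $V = s_1 \cdots s_l$ be a positive word in $\cA$. The element $r_{V'V''}$ is the product of $r_{V'}$ and a $G$-conjugate of $r_{V''}$. So $r_V$ is a product of $G$-conjugates of $r_{s_1}, \ldots, r_{s_l}$. It is also the product of $x_0^{-1}$, a $G$-conjugate of $x_0$, $u(V)$ and $v(V)^{-1}$. Therefore
\[ \Big| \sum_j f(r_{s_j}) - f(u(V)) + f(v(V)) \Big| \leq (l+2) D. \]

Add these estimates over a solution of value $\sigma = p/n$, taking the second one $m$ times. By \eqref{eq:solution},
\[ n \Big| \sum_{j=1}^k f(y_j) \Big| \leq \big( 2mn - p + mn|\cA| + 2m|\mathbf{V}| \big) D. \]
Repeating $\mathbf{W}$ many times, and replacing each $V \in \mathbf{V}$ by the corresponding power, preserves $p/n$ and makes $|\mathbf{V}|/n$ arbitrarily small. Hence
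\[ |f(g)| \leq \big(k - 1 + 2m + m|\cA| - \sigma\big) D = (2q - \sigma) D, \]
and Theorem \ref{thm:bavard} applies.
\end{proof}

Given a homogeneous quasimorphism $f$ on $K_2$, extendability provides a homogeneous quasimorphism $\hat f$ on $G$ such that
\[ \hat f(Vh) = f(h) - f(u(V)) \qquad (V \in K_1,\ h \in K_2). \]

\begin{proposition}
\label{prop:lower}
If $f$ is a certificate of value $\sigma$ and $m \geq 2D(\hat f)$, then $\scl_G(g) \geq q - \sigma/2$.
\end{proposition}

\begin{proof}
View $g$ as a cyclic word in which the letters $x_i^{\pm 1}, z_j^{\pm 1}$ alternate with elements of $P$, possibly trivial, which we call \emph{syllables}. They are of five types:
\begin{itemize}
\item[(i)] the trivial syllables between $z_j$ and $z_{j+1}^{-1}$, with $j$ taken modulo $k$;
\item[(ii)] the syllables $a$ and $b$, between $x_i^{-1}$ and $x_i$;
\item[(iii)] the other syllables inside the conjugates of $w_a$ and $w_b$, which are $1$ or $d^{-1}$;
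\item[(iv)] the syllables $s\,u(s)$, between $x_0^{-1}$ and $x_0$;
\item[(v)] the other syllables inside the conjugates of the $r_s$, which are $1$ or $(s\,v(s))^{-1}$.
\end{itemize}
A syllable followed by a letter $\xi$, and a syllable preceded by $\xi^{-1}$, always have the same type.

Let $S$ bound $g$ with degree $n$. It is a labelled surface with $2n(2q+1)$ letters. Cut along matching arcs until none remain. Call the result $S'$, let $t$ be its number of letters, and put $c = -\chi^-(S')$. By Lemma \ref{lem:matching}, $c \geq 5t$. Each run of $S'$ is a string of syllables of a single type.

Let $\Delta$ be the number of disc components of $S'$ without letters. There are at most $t$ other discs, and we made $n(2q+1) - t/2$ cuts. Therefore
\begin{equation}
\label{eq:euler}
-\chi^-(S) \geq -\chi(S) \geq n(2q+1) + c - \Delta - \tfrac32 t.
\end{equation}

We first bound $\Delta$. Each disc that it counts is bounded by a closed run with trivial label. Closed runs of types (ii), (iv) and (v) have non-trivial labels. A closed run of type (i) has at least $k$ syllables, so there are at most $n$ of them.

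Consider a closed run of type (iii) with trivial label. It contains no syllable $d^{-1}$. It does not contain the first syllable of $z_j^{-1} w_a z_j$ either, because in a closed run this is preceded by the last one, which is $d^{-1}$. So all its syllables come from the conjugate of $w_b$. The run passes through a cut at each of $x_1, \ldots, x_m$. On its other side, each of these cuts joins two syllables $b$. If $\beta$ is the total number of junctions $bb$ in runs of type (ii), we conclude that
\begin{equation}
\label{eq:discs}
\Delta \leq n + \beta/m.
\end{equation}

We now bound $\beta$ by adding up the values of $\hat f$ on all runs. Runs of types (i) and (iv) contribute $0$. A non-trivial run of type (v) reads $(Vv(V))^{-1}$ for a positive word $V$, and contributes $f(u(V)) - f(v(V)) \geq 0$. Runs of type (iii) contribute $-nmf(d)$ in total. Runs of type (ii) are positive words containing each of $a, b$ a total of $nm$ times, so they contribute at least $\beta + nm(\eta_a + \eta_b)$. The sum is therefore at least $\beta - nm\sigma$.

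On the other hand, each letter occurs in $\partial S'$ as often as its inverse, so the values of $\hat f$ on the letters add up to zero. Splitting the boundary components into letters and runs changes the sum of their values by at most $2tD(\hat f)$. By \eqref{eq:surface}, the sum over all runs is at most $(c + 2t)D(\hat f)$. Since $m \geq 2D(\hat f)$, we get
\[ \beta/m \leq n\sigma + c/2 + t. \]
Together with \eqref{eq:euler} and \eqref{eq:discs}, this gives
\[ -\chi^-(S) \geq n(2q - \sigma) + \tfrac12 (c - 5t) \geq n(2q - \sigma). \qedhere \]
\end{proof}

\subsection{The proof of Theorem \ref{thm:criterion}}
\label{s:criterion}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By Lemma \ref{lem:schottky}, each $K_i$ has extendable free subgroups of every rank at least $2$. A product of two such subgroups is extendable in $K_1 \times K_2$, and hence in $G$. So we may choose the ranks of $K_1$ and $K_2$ freely.

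For the Fibonacci system we have $q = 3m + \frac12$. For all large $m$, Propositions \ref{prop:fib}, \ref{prop:upper} and \ref{prop:lower} give
\[ \scl_G(g) = \scl_{G,N}(g) = 3m + \frac12 - \frac1{2\tau} = 3m + \frac{3-\sqrt5}{4}. \]

For the systems of Proposition \ref{prop:word}, the data $\cA, u, v, f$ do not depend on $a$. So we can fix $m$, $q$ and the elements $x_i, z_j$ once and for all, and then $g$ is computable from $a$. If $a \neq 1$ in $Q$, then $\scl_G(g) = \scl_{G,N}(g) = q$. If $a = 1$ in $Q$, then $\scl_G(g) \leq \scl_{G,N}(g) < q$. An algorithm for any of the comparisons in the statement would thus solve the word problem in $Q$.
\end{proof}

\section{Proofs of the main results}
\label{s:proofs}

It remains to find extendable products of free groups.

\subsection{Subsurfaces and free factors}

The group $\PGL$ is the automorphism group of the Farey graph. Its vertex stabilisers are infinite dihedral, so every homogeneous quasimorphism vanishes on them. Let $\Gamma(2)$ be the level $2$ subgroup of $\mathrm{PSL}_2(\mathbb{Z})$. By Lemma \ref{lem:schottky}, it contains a subgroup $L_1 * L_2$ that is extendable in $\PGL$, where $L_1$ and $L_2$ are free of rank $2$. Using the retractions onto the factors, any homogeneous quasimorphisms on $L_1$ and $L_2$ have a common extension to $\PGL$.

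We write $\Mod^\pm(\Sigma)$ for the extended mapping class group. A subsurface has \emph{complexity one} if it is a one-holed torus or a four-holed sphere, where holes may be punctures. Its curve graph is then a Farey graph, and the mapping classes supported on it realise all of $\Gamma(2)$.

\begin{proposition}
\label{prop:surface}
Let $Y_1, Y_2$ be disjoint essential subsurfaces of complexity one in an orientable surface $\Sigma$ of finite type. Let $K_i$ be a lift of $L_i$ to mapping classes supported on $Y_i$. Then $K_1 \times K_2$ is extendable in $\Mod^\pm(\Sigma)$.
\end{proposition}

\begin{proof}
Let $\bY$ consist of the curve graphs of all essential subsurfaces of complexity one, with the subsurface projections of \cite{MM}. By \cite[Section 5]{BBF15}, there is a finite-index subgroup such that distinct subsurfaces in the same orbit overlap, and (P0)--(P2) hold on each orbit. We may take this subgroup to be normal, and we use its finitely many orbits as colours.

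Choose a finite filling set of curves $\mu$. We require it to contain the boundary of one subsurface of each colour, the boundaries of $Y_1$ and $Y_2$, and curves that fill the complement of $Y_1 \cup Y_2$. Set $\pi_Y(g) = \pi_Y(g\mu)$. The diameter of this set is bounded in terms of the intersection numbers in $\mu$, so Remark \ref{rem:points} gives a projection system.

Every $Y \neq Y_1, Y_2$ is cut by a curve of $\mu$ that is fixed by $K_1 \times K_2$. So $d_Y(1,g)$ is uniformly bounded for such $Y$ and for $g \in K_1 \times K_2$. Given homogeneous quasimorphisms on $K_1$ and $K_2$, take their common extension to $\PGL$ and apply Lemma \ref{lem:extend}.
\end{proof}

\begin{proposition}
\label{prop:factor}
Let $n \geq 3$ and $r \in \{1,2\}$, and write $F_n = A_1 * \cdots * A_r * A'$, where each $A_i$ has rank $2$. Let $K_i \leq \Aut(A_i)$ be a lift of $L_i$, extended by the identity on the other factors. Then $K_1 \times \cdots \times K_r$ embeds in $\Out(F_n)$ as an extendable subgroup.
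\end{proposition}

\begin{proof}
For a free factor $A$ of rank $2$, the free splitting complex of $A$ is equivariantly quasi-isometric to the Farey graph. Let $\bY$ consist of these Farey graphs, one for each conjugacy class. A marked graph $R$ determines a splitting $A|R$ of $A$, namely the core of the corresponding cover. Collapsing edges of $R$ collapses edges of $A|R$. As the spine of Outer space is connected, the distance between $A|R$ and $A|R'$ is bounded in terms of $R$ and $R'$ alone.

By the Main Theorem of Bestvina and Feighn \cite{BFsub}, there is an equivariant finite colouring such that (P0)--(P2) hold within each colour. Here $\pi_A(\hat A)$ is coarsely $A|R'$, for any marked graph $R'$ containing $\hat A$ as a subgraph. Choose a marked graph $R$ adapted to the given decomposition, in which the $A_i$ are disjoint roses, and set $\pi_A(g) = A|gR$. Comparing $R$ with one graph $R'$ for each colour shows that Remark \ref{rem:points} applies.

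Collapsing the roses of the $A_i$ gives a free splitting $T$ that is fixed by every $g \in \prod_i K_i$. A free factor $A$ of rank $2$ that is not conjugate to any $A_i$ is not elliptic in $T$. So $A|R$ and $A|gR$ have a common non-trivial collapse, and $d_A(1,g)$ is uniformly bounded. The group $\prod_i K_i$ acts faithfully on the union of the Farey graphs of the $A_i$, so it embeds. We conclude by Lemma \ref{lem:extend}, as before.
\end{proof}

\subsection{Inner automorphisms of free groups}

Let $F$ be free on $e_1, \ldots, e_n$, where $n \geq 3$, and identify $F$ with $\Inn(F)$. Put
\[ A = \langle e_1, e_2 \rangle, \qquad c = e_1e_2e_1^{-1}e_2^{-1}, \qquad E = \langle c, e_3, \ldots, e_n \rangle. \]
Let $\Omega \leq \Aut(F)$ be the subgroup that fixes $E$ pointwise. It commutes with $E$. It preserves $A$, which is the smallest free factor containing $c$. It contains $e_1 \mapsto e_1e_2$ and $e_2 \mapsto e_2e_1$, so its image in $\Out(A)$ contains $\mathrm{SL}_2(\mathbb{Z})$.

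\begin{proposition}
\label{prop:inner}
There is a free subgroup $K \leq E$ of rank $2$ such that every homogeneous quasimorphism on $K$ extends to a homogeneous quasimorphism on $\Aut(F)$ that vanishes on $\Omega$.
\end{proposition}

We will show that the automorphic images of $K$ form a projection system. As in \cite{GH}, the point is that projections to $K$ can be computed in any Cayley tree of $F$.

For $\psi \in \Aut(F)$, let $T_\psi$ be the Cayley tree for the basis $\psi(e_1), \ldots, \psi(e_n)$. The letter $T$ always denotes one of these trees. We write $\|g\|_T$ for translation length, and $T^L$ for the minimal subtree of a subgroup $L$.

Fix positive words $u_1, \ldots, u_r$ in $c, e_3, \ldots, e_n$, with $r \geq 4$, such that none is a proper power and no two are conjugate, even up to inversion. We require the list to include each of $c, e_3, \ldots, e_n$, and the product of any two distinct ones in some order. Put $\ell(T) = \max_i \|u_i\|_T \geq 1$.

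\begin{lemma}
\label{lem:shorten}
For every $T$ there are $\omega \in \Omega$ and a vertex $x \in T$ that each $\omega(e_i)$ moves by at most $14\,\ell(T)$.
\end{lemma}

\begin{proof}
Write $\ell = \ell(T)$. If the axes of $s$ and $s'$ are at distance $\delta > 0$, then $\|ss'\|_T \geq 2\delta$. By Helly's property for subtrees, some vertex $x$ is within $\ell$ of the axes of all of $c, e_3, \ldots, e_n$. So these elements move $x$ by at most $3\ell$.

The loop $c$ crosses every edge of $T^A/A$, as it lies in no proper free factor of $A$. So this graph has at most $\ell$ edges, and some basis $e_1', e_2'$ of $A$ moves some vertex $y$ by at most $2\ell$. By Nielsen's theorem, the commutator of this basis is conjugate in $A$ to $c^{\pm 1}$. After swapping and conjugating the basis, and translating $y$ accordingly, the commutator is equal to $c$. Then $c$ moves $y$ by at most $8\ell$, so $y$ is within $4\ell$ of the axis of $c$. Conjugating further by a power of $c$, we arrange that $d(x,y) \leq 6\ell$. Let $\omega$ send $e_1, e_2$ to $e_1', e_2'$.
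\end{proof}

Sending $1$ to $x$ defines an equivariant $14\ell(T)$-Lipschitz map $h \colon T_\omega \to T$. By bounded cancellation \cite[Lemma 3.1]{BFH}, the image under $h$ of a geodesic lies within $14n\,\ell(T)$ of the geodesic with the same endpoints.

Order the indices as $i_1, \ldots, i_r$, with $i_1 = 2$ and $i_r = 3$. For a large integer $R$, let $K = \langle k_1, k_2 \rangle$, where
\[ k_1 = u_1^{R} u_2^{2R} \cdots u_r^{rR}, \qquad k_2 = u_{i_1}^{(r+1)R} u_{i_2}^{(r+2)R} \cdots u_{i_r}^{2rR}. \]
We call these $2r$ powers and their inverses \emph{blocks}. In a reduced word in $k_1, k_2$, consecutive blocks are powers of different $u_i$. So the cancellation between them is bounded independently of $R$. In particular $K$ is free, and we write $|k|$ for word length in $k_1, k_2$.

\begin{lemma}
\label{lem:rigid}
There is a constant $C$ such that the following hold for all sufficiently large $R$.
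\begin{enumerate}
\item For every $T$, with $x$ as in Lemma \ref{lem:shorten}, and for every $k \in K$,
\[ \tfrac12 R\, \ell(T)\, |k| \leq d(x,kx) \leq C R\, \ell(T)\, |k|. \]
\item If $\psi \in \Aut(F)$ and $\psi(K) \cap K \neq 1$, then $\psi \in K \times \Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
All implicit constants in this proof are independent of $R$ and $T$.

The upper bound in Item 1 holds because $h$ is Lipschitz. For the lower bound, choose $u_i$ with $\|u_i\|_T = \ell(T)$. Since $\omega$ fixes $E$, the geodesic from $1$ to $k$ reads the same word in $T_\omega$ as in $T_1$. It contains $|k|$ disjoint subsegments that read $u_i^{\pm(R - O(1))}$. The endpoints of each of these are sent by $h$ to points at distance at least $(R - O(1))\ell(T)$. By bounded cancellation, $d(x,kx) \geq (R - O(1))\,\ell(T)\,|k|$.

For Item 2, let $\psi(k) = k'$, where $k, k' \in K$ are non-trivial. Write $\|k\|$ for cyclically reduced length in $K$. Apply Item 1 to powers of $k$ and $k'$, in the trees $T_1$, $T_{\psi^{-1}}$ and $T_\psi$. With $C_1 = C\ell(T_1)$, we get
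\[ \tfrac12 R\, \ell(T_{\psi^{-1}}) \|k\| \leq \|k'\|_{T_1} \leq C_1 R \|k'\|, \qquad \tfrac12 R \|k'\| \leq \|k\|_{T_1} \leq C_1 R \|k\|. \]
Hence $\ell(T_{\psi^{-1}}) \leq 4C_1^2$. By Lemma \ref{lem:shorten}, after precomposing with an element of $\Omega$, the outer class of $\psi$ lies in a finite set that does not depend on $R$.

Up to gaps of length $O(1)$, the axis of $k$ in $T_1$ is a concatenation of segments, one for each block. The $j$-th segment follows the oriented axis of a conjugate $v_j$ of some $u_i^{\pm 1}$ for $\rho_j + O(1)$ periods, where $\rho_j \in \{R, 2R, \ldots, 2rR\}$. Likewise, the axis of $k'$ has data $v_j', \rho_j'$. Since $\psi$ is a uniform quasi-isometry, the axis of $k'$ has a second such decomposition, with data $\psi(v_j), \rho_j$.

All these elements have bounded translation length, and none is a proper power. So two of their axes either coincide or overlap in length $O(1)$. For large $R$, the two decompositions therefore agree up to $O(1)$. After reindexing, $\psi(v_j) = v'_j$ and $\rho_j = \rho'_j$ for all $j$.

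The sequence of exponents determines the sequence of letters $k_1^{\pm 1}, k_2^{\pm 1}$. So, after composing $\psi$ on both sides with elements of $K$, we may assume that $\psi$ fixes the $r$ elements $v_j$ that belong to the path from $1$ to $k_1$, or to the path from $1$ to $k_2$. In the first case, these are $u_1$, $u_1^R u_2 u_1^{-R}$, and so on, up to inversion. It follows inductively that $\psi$ fixes every $u_i$, so $\psi \in \Omega$. The second case is the same.
\end{proof}

Fix such an $R$; from now on, constants may depend on it. Let $\bY$ be the set of subgroups $\psi(K)$. By Lemma \ref{lem:rigid}, distinct members of $\bY$ intersect trivially, and the stabiliser of $K$ is $K \times \Omega$. We view $\psi(K)$ as the copy of the Cayley tree of $K$ with vertex set $\psi \cdot (K \times \Omega)/\Omega$.

Let $\bar T$ be obtained from $T_1$ by collapsing all edges labelled $e_1$ or $e_2$, and let $\bar o$ be the image of the vertex $1$. The group $K$ acts freely and cocompactly on $\bar T^K$. The group $\Omega$ acts on $\bar T$, and fixes $\bar T^K$ and $K\bar o$ pointwise. For $X \in \bY \setminus \{K\}$, project the minimal subtree or fixed vertex of $X$ in $\bar T$ to $\bar T^K$. Let $\pi_K(X)$ consist of those $k \in K$ for which $k \bar o$ is a nearest orbit point to some point of this projection. This is equivariant under $K \times \Omega$, so it defines $\pi_Y(X)$ for all distinct $X, Y \in \bY$.

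Let $d^T_Y(X,X')$ be the diameter of the projection of $T^X \cup T^{X'}$ to $T^Y$. For $Y = \psi(K)$, let $\ell_Y(T) = \max_i \|\psi(u_i)\|_T$. By Lemma \ref{lem:rigid}(1), the graph $T^Y/Y$ has $O(\ell_Y(T))$ edges.

\begin{lemma}
\label{lem:persist}
The quantities $d_Y(X,X')$ and $d^T_Y(X,X')/\ell_Y(T)$ agree up to multiplicative and additive constants that are independent of $X$, $X'$, $Y$ and $T$.
\end{lemma}

\begin{proof}
We may assume that $Y = K$. Let $\omega$ and $h \colon T_\omega \to T$ be as above. Since $\omega$ preserves $A$ and fixes $e_3, \ldots, e_n$, the tree $T_\omega$ also collapses onto $\bar T$. A collapse commutes with projections between subtrees. It restricts to a quasi-isometry $T_\omega^K \to \bar T^K$, whose constants do not depend on $\omega$, because $\omega$ fixes $E$. So $d_K(X,X')$ and $d^{T_\omega}_K(X,X')$ are comparable.

The diameter of the projection of $T^X \cup T^{X'}$ is that of the projection of its ends. These ends are not in $\partial K$, because $X$ and $X'$ meet $K$ trivially. Let $\zeta \in \partial F \setminus \partial K$ project to $y \in T_\omega^K$ and to $y' \in T^K$. Choose $\alpha, \alpha' \in \partial K$ such that $y'$ lies on the line $(\alpha,\alpha')$ of $T$. In $T_\omega$, the point $y$ lies on both lines $(\alpha,\zeta)$ and $(\alpha',\zeta)$, and on some line with both ends in $\partial K$. By bounded cancellation, $h(y)$ is within $O(\ell(T))$ of the ray $[y',\zeta)$ and of $T^K$, and hence of $y'$.

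By Lemma \ref{lem:rigid}(1), $h$ restricts to a uniform quasi-isometric embedding of $T_\omega^K$, once distances in $T$ are divided by $\ell(T)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inner}]
We check the three axioms, using Lemma \ref{lem:persist} each time.

For (P0), let $X = \psi(K) \neq Y$ and take $T = T_\psi$. Then $T^X/X$ has a fixed number $v$ of vertices. The projection of $T^X$ to $T^Y$ is a point, or is equal to $T^X \cap T^Y$. The graph $T^Y/Y$ has rank $2$, so it has at most two branch points. If $T^X \cap T^Y$ contained more than $2v$ branch points of $T^Y$, then two of them would lie in the same $X$-orbit and in the same $Y$-orbit. As $F$ acts freely, this would give $X \cap Y \neq 1$. So the intersection has diameter $O(\ell_Y(T))$, which proves (P0).

For (P1), suppose that $d_Y(X,X')$ is large, and work in any tree $T$. By (P0), the projections of $T^X$ and $T^{X'}$ to $T^Y$ are disjoint. So every geodesic from $T^{X'}$ to $T^X$ meets $T^Y$ before it reaches $T^X$. Hence $d^T_X(Y,X') = d^T_X(Y,Y)$, and $d_X(Y,X')$ is uniformly bounded.

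For (P2), fix a segment $I$ in $T_1$ joining $T_1^X$ to $T_1^{X'}$. If $d_Y(X,X')$ exceeds a uniform constant, then $I \cap T_1^Y$ has length at least $\ell_Y(T_1)$. So $T_1^Y$ contains a vertex of $I$, and the size of $T_1^Y/Y$ is bounded in terms of the length of $I$. Only finitely many subgroups $Y$ have these properties.

For $\psi \in \Aut(F)$, set $\pi_Y(\psi) = \pi_Y(\psi(K))$ if $Y \neq \psi(K)$, and let $\pi_{\psi(K)}(\psi)$ be the vertex $\psi\Omega$. By Remark \ref{rem:points}, this is a projection system. For $\psi \in K \times \Omega$ and $Y \neq K$, the distance $d_Y(1,\psi)$ is uniformly bounded by (P0). Since $\Omega$ acts trivially on the Cayley tree of $K$, Lemma \ref{lem:extend} with $\Gamma = K$ gives the result.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:sacl} and \ref{thm:scl}}
\label{s:end}

Mapping class groups and extended mapping class groups of the surfaces considered here are acylindrically hyperbolic, and so is $\Out(F_n)$ (see \cite[Section 8]{Osin}). For $\Aut(F_n)$ this is a theorem of Genevois and Horbez \cite{GH}.

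\begin{proof}[Proof of Theorem \ref{thm:sacl}]
Let $G = \Aut(N)$, so that $\sacl_N = \scl_{G,N}$. A finite normal subgroup of $G$ meets $N$ trivially, so it centralises $N$, and is therefore trivial. A word in the generators of $G$ that represents an inner automorphism can be converted effectively into a word in the generators of $N$. So it suffices to find $K_1 \times K_2$ as in Theorem \ref{thm:criterion}.

Let $N$ be free. Take $K_2 = K$ from Proposition \ref{prop:inner}, and let $K_1 \leq \Omega$ be a lift of $L_1$. By Proposition \ref{prop:factor}, a homogeneous quasimorphism on $K_1$ extends to $\Out(N)$, and its pullback to $G$ vanishes on $K_2$. By Proposition \ref{prop:inner}, a homogeneous quasimorphism on $K_2$ has an extension that vanishes on $K_1$. Adding the two shows that $K_1 \times K_2$ is extendable.

Let $N$ be the fundamental group of a closed surface. Then $G = \Mod^\pm(\Sigma)$, where $\Sigma$ is the surface with one marked point, and $N$ is the point-pushing subgroup \cite[Chapters 4 and 8]{FM}. Let $Y_1$ be a one-holed torus, and let $Y_2$ be a disjoint pair of pants containing the marked point. Then $Y_2$ has complexity one in $\Sigma$, and pushing the point inside $Y_2$ realises $\Gamma(2)$. So Proposition \ref{prop:surface} applies with $K_2 \leq N$.
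\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scl}]
We have just found an extendable product in $\Aut(F_n)$. For $\Out(F_n)$ with $n \geq 4$, use Proposition \ref{prop:factor} with $r = 2$. A surface with $3\gamma - 3 + p \geq 3$ contains two disjoint subsurfaces of complexity one, so Proposition \ref{prop:surface} applies to it.

In each case, pass to the quotient by the maximal finite normal subgroup. This quotient is acylindrically hyperbolic and has no non-trivial finite normal subgroup \cite[Lemma 5.10]{Hull}. Homogeneous quasimorphisms factor through it, so $\scl$ is unchanged, and $K_1 \times K_2$ embeds in it as an extendable subgroup. Now apply Theorem \ref{thm:criterion} with $N = G$.
\end{proof}

\section{Outlook}
\label{s:outlook}

\subsection{Low complexity}

Our method needs an extendable product of two non-abelian free groups. The group $\Out(F_2)$ and the mapping class groups of complexity one are virtually free, so $\scl$ is rational on them by \cite{CalFree}. This leaves a few cases that our arguments do not reach.

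\begin{question}
Is $\sacl$ rational on $F_2$? Is $\scl$ rational on $\Aut(F_2)$, on $\Out(F_3)$, or on the mapping class groups of the five-punctured sphere and the twice-punctured torus?
\end{question}

\subsection{The spectrum}

Propositions \ref{prop:upper} and \ref{prop:lower} turn any system whose solutions approach the value of a certificate into an exact value of $\sacl$. We have only used a quadratic irrational.

\begin{question}
Does $\sacl$ take transcendental values on free groups? Does $\scl$ take transcendental values on mapping class groups?
\end{question}

Finally, our undecidability results concern exact comparison. When $a = 1$ in $Q$, the amount by which we show that $\sacl(g)$ falls below $q$ depends on the length of a derivation of this equality. So the following remains possible.

\begin{question}
Is there an algorithm that approximates $\sacl$ on a free group, or $\scl$ on a mapping class group, to any prescribed accuracy?
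\end{question}

\end{document}
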